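\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\R}{{\bf R}}
\newcommand{\ep}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\G}{{\cal G}}
\newtheorem{lemma}{Lemma}
\newtheorem{theo}{Theorem}
\newtheorem{rem}{Remark}
\newtheorem{cor}{Corollary}

\begin{document}
\title{{\bf Junction of twin lamellae and the regularity threshold\\ in the two-well problem}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract} - We study the planar inclusion $\nabla u\in SO(2)A\cup SO(2)B$ for two wells with the same determinant. By a theorem of Dolzmann and M\"uller, solutions with $\nabla u\in BV$ are locally simple laminates. We show that this rigidity fails immediately below $BV$. Every affine boundary datum in the relative interior of the quasiconvex hull is attained by a solution whose gradient lies in $W^{\sigma,p}$ for all $\sigma p<1$, and this range is optimal. For these data, the minimum of the elastic energy plus $\ep$ times the surface energy is $\ep^{1-o(1)}$, far below the Kohn--M\"uller order $\ep^{2/3}$.

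\tableofcontents

\section{Introduction}

Let $\Omega$ be a bounded Lipschitz domain in $\R^2$, occupied by a crystal with two variants of martensite. Its stress-free deformations with affine boundary values are the solutions of
\begin{equation}\label{pb}
u\in W^{1,\infty}(\Omega;\R^2),\qquad \nabla u\in K\mbox{ a.e. in }\Omega,\qquad u(x)=Fx\mbox{ on }\partial\Omega,
\end{equation}
where

$\bullet$ $K=SO(2)A\cup SO(2)B$, with $\det A=\det B=1$ and $A^TA\ne B^TB$ (any other common positive determinant is reduced to 1 by scaling);

$\bullet$ $F$ belongs to the relative interior $U$ of the quasiconvex hull of $K$, described in Section 2.1.

Problem (\ref{pb}) has solutions, constructed by M\"uller and \v Sver\'ak \cite{MS} by convex integration. None of them has $\nabla u\in BV$, by the theorem of Dolzmann and M\"uller \cite{DM}. The question is where, between $L^\infty$ and $BV$, flexibility turns into rigidity. We prove that solutions exist in every space $W^{\sigma,p}$ which allows the gradient to jump across a line.

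Our construction resembles the treatment of a junction by Gaudiello, Monneau, Mossino, Murat and Sili \cite[Section 6.3]{GMMMS}. They join a thin beam to a thin plate in a layer whose thickness is the radius of the beam. Finitely many junction conditions keep the rescaled strain in that layer under control, so that the layer is negligible in the limit. We use none of their estimates, but a similar picture holds for the lamellae of a twin, which are thin plates of the two variants. They are joined to a transverse wall in a layer whose thickness tends to zero with their spacing. Here the junction conditions are algebraic relations at the tip of each lamella. They keep the gradient in the layer in a compact subset of $U$ that does not depend on the spacing. The layer is then negligible for a weight adapted to $W^{s,1}$, $s<1$, and the construction can be repeated inside it.

The model and the formula for the hull are due to Ball and James \cite{BJ}. Fractional regularity of convex integration solutions was first obtained by R\"uland, Zillinger and Zwicknagl (see \cite{RZZ}). The closest work is that of Della Porta and R\"uland \cite{DPR}, who solve (\ref{pb}) with $\nabla u\in W^{\sigma,p}$ for $\sigma p$ below some exponent in $(0,1)$ given by their scheme. To our knowledge this is the best earlier result. The threshold problem and its relation to energy scaling are discussed in \cite{RTZ}. The scaling $\ep^{2/3}$ of Kohn and M\"uller \cite{KM} was proved for the present wells by Chan and Conti \cite{CC}, for a datum on the relative boundary of $U$. The scaling problem for interior data is studied by Lorent \cite{Lo}. From \cite{MS} and \cite{DPR} we keep the general plan of successive piecewise affine, area preserving laminations.

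\section{The result}

\subsection{The wells and the boundary data}

Since $\det A=\det B$, the nonzero matrix $A^TA-B^TB$ is indefinite. Hence there are independent vectors $e,f$ with $|Ae|=|Be|=|Af|=|Bf|=1$. If $\det G=1$, then
\begin{equation}\label{gram}
(Ge\cdot Gf)^2=|Ge|^2|Gf|^2-\det(e,f)^2 .
\end{equation}
So $|Ge|$ and $|Gf|$ determine $G^TG$ up to the sign of $Ge\cdot Gf$. It follows that $Ae\cdot Af=-Be\cdot Bf\neq0$ and
\[
K=\{G:\ \det G=1,\ |Ge|=|Gf|=1\}.
\]
We set
\[
U=\{G:\ \det G=1,\ |Ge|<1,\ |Gf|<1\}.
\]
Its closure $\overline U$ is the quasiconvex hull of $K$ (see \cite{BJ}).

\subsection{The main result}

\begin{theo} Let $F\in U$.

1) Problem (\ref{pb}) has a solution $u$ such that
\[
\nabla u\in W^{\sigma,p}(\Omega)\quad\mbox{for all }\sigma\in(0,1),\ p\in[1,\infty)\mbox{ with }\sigma p<1.
\]

2) It has no solution with $\nabla u\in BV(\Omega)$, and none with $\nabla u\in W^{\sigma,p}(\Omega)$ if $\sigma p\ge1$.
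\end{theo}

Part 2 follows from known theorems and shows that part 1 is optimal.

\begin{rem} Two distinct rank-one connected wells in $\R^{n\times n}$ with equal positive determinants can be brought to the form $SO(n)\cup SO(n)\,{\rm diag}(\lambda,1/\lambda,1,\dots,1)$. The maps $(u(x_1,x_2),x_3,\dots,x_n)$ then show that, for such wells, the rigidity of \cite{DM} fails for all $\sigma p<1$ in every dimension.
\end{rem}

\subsection{Back to the energy}

For $0<\ep<1$, let
\[
{\cal E}^\ep=\inf\Big\{\int_\Omega\dist^2(\nabla v,K)\,dx+\ep|D\nabla v|(\Omega):\ v\in H^1(\Omega;\R^2),\ v=Fx\mbox{ on }\partial\Omega\Big\}.
\]

\begin{cor} Let $F\in U$. For every $s<1$ one has ${\cal E}^\ep\le C_s\,\ep^s$, while ${\cal E}^\ep/\ep\to\infty$ as $\ep\to0$. In particular $\log{\cal E}^\ep/\log\ep\to1$.
\end{cor}

\begin{rem} We do not determine the growth of ${\cal E}^\ep/\ep$, and we do not treat wells with different determinants.
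\end{rem}

{\bf Sections 3 and 4 prepare the tools, Section 5 constructs the junction, and Section 6 proves both statements.}

\section{The weights and the stream functions}

Throughout, $s\in(0,1)$ and $\alpha=1-s$. Unless otherwise stated, positive constants $c,C$ may depend on the wells and on $s$, and $a\simeq b$ means $cb\le a\le Cb$. The constructions themselves never depend on $s$.

\subsection{The weight of a piecewise affine map}

For a bounded open set $E$ and a function $h$ on $\R^2$, we set
\[
\omega(E)=\int_E\dist(x,\partial E)^{-s}\,dx,\qquad [h]_s=\int_{\R^2}\int_{\R^2}\frac{|h(x)-h(x')|}{|x-x'|^{2+s}}\,dx\,dx'.
\]
The weight $\omega$ is additive over connected components and finite on Lipschitz domains. A bi-Lipschitz map of the plane changes it by a bounded factor. Moreover
\begin{equation}\label{om}
\omega(rE)=r^{1+\alpha}\omega(E),\qquad [1_E]_s\le C\omega(E).
\end{equation}

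A Lipschitz map is {\em piecewise affine} if it is affine on each of countably many disjoint open sets, its {\em cells}, which cover its domain up to a null set. The weight of a family of cells is the sum of their weights. A cell is {\em residual} if the gradient on it is not in $K$. The {\em total weight} of the map is the weight of all its cells, and its {\em residual weight} is that of its residual cells.

A {\em pattern} for a matrix $G$ is a piecewise affine map on a parallelogram $P$ which equals $Gx$ on $\partial P$. We require that $P$ have diameter at most 2 and contain a disc of radius $r_0$. The number $r_0>0$ depends only on the wells and is fixed in Section 5.5.

\begin{lemma}\label{sub}
Let $u$ be piecewise affine. Select a family of its cells, of weight $\omega_0$, and for each of them a pattern for its gradient. Assume that all gradients involved lie in $\overline U$. Then $u$ can be modified inside the selected cells into a piecewise affine map $\tilde u$, whose new cells are homothetic copies of cells of the patterns, with the same gradients. Moreover:

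(i) a class of cells of weight at most $a$ in each pattern produces cells of weight at most $Ca\omega_0$;

(ii) if the patterns have total weight at most $a$, then $[\nabla\tilde u-\nabla u]_s\le C(1+a)\omega_0$.
\end{lemma}

Proof: Let $E$ be a selected cell, with gradient $G$ and pattern $v:P\to\R^2$. Take a Whitney decomposition of $E$ in the dyadic grid generated by $P$. It consists of disjoint copies $x_i+r_iP$ on which $\dist(\cdot,\partial E)\le Cr_i$, so that $\sum r_i^{1+\alpha}\le C\omega(E)$. On $x_i+r_iP$, add to $u$ the function $r_iw((x-x_i)/r_i)$, where $w(x)=v(x)-Gx$. These functions are uniformly Lipschitz and vanish on the boundaries of the copies. Both estimates follow from (\ref{om}).

\subsection{The maps defined by a stream function}

To preserve area exactly, we use the classical midpoint generating function of Poincar\'e. Let $J$ be the rotation by $\pi/2$. For a symmetric matrix $H$ with $\det H\ge-1$, put
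\[
\G(H)=(I+\tfrac12JH)(I-\tfrac12JH)^{-1}.
\]
Since $\det(I\pm\frac12JH)=1+\frac14\det H$, we have $\det\G(H)=1$. Also
\begin{equation}\label{cay}
\G(H)=I+JH\ \mbox{ if }\det H=0,\qquad \G(H)=I+JH+O(|H|^2)\ \mbox{ as }H\to0 .
\end{equation}
We write $\psi\in C^{1,1}$ when $\nabla\psi$ is Lipschitz on $\R^2$.

\begin{lemma}\label{gen}
Let $\psi\in C^{1,1}$ be a quadratic polynomial outside a compact set, with $|\nabla^2\psi|\le M$ and $\det\nabla^2\psi\ge-1$ a.e. Then $Z_\pm(x)=x\pm\frac12J\nabla\psi(x)$ are bi-Lipschitz maps of $\R^2$, with constants depending only on $M$. The map $\Phi_\psi=Z_+\circ Z_-^{-1}$ satisfies $(\nabla\Phi_\psi)\circ Z_-=\G(\nabla^2\psi)$ a.e.
\end{lemma}

Proof: The maps $Z_\pm$ are Lipschitz, have Jacobian at least $3/4$, and are affine and invertible outside a compact set. By Ball's global invertibility theorem \cite{Ba}, such a map is a homeomorphism with a Sobolev inverse, whose gradient is the inverse matrix of its gradient. This inverse matrix is bounded in terms of $M$. The formula is the chain rule.

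\medskip
If $\psi$ is quadratic on an open set $E$, then $\Phi_\psi$ is affine on $Z_-(E)$, and $\omega(Z_-(E))\le C\omega(E)$. So weights can be counted on the stream function. The following approximation lemma is proved in the Appendix.

\begin{lemma}\label{ps}
Let $\psi\in C^{1,1}$, let $O$ be bounded and open, and let $0<\eta<1/2$. Assume that $\nabla^2\psi\in{\cal C}$ a.e. in $O$, where ${\cal C}$ is a compact convex set of matrices of norm at most $M$. Then there is $\tilde\psi\in C^{1,1}$, with $\tilde\psi=\psi$ and $\nabla\tilde\psi=\nabla\psi$ outside $O$, which is quadratic on each triangle $T$ of a locally finite triangulation of $O$, and
\[
\dist(\nabla^2\tilde\psi,{\cal C})\le CM\eta\ \mbox{ a.e. in }O,\qquad\sum_T\omega(T)\le C\eta^{-3}\omega(O).
\]
The constant in the first inequality is universal.
\end{lemma}

\section{The simple laminates}

In the next lemma the cut-off produces no error near $F_+$, so that $F_+$ may lie in a well.

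\begin{lemma}\label{lam}
Let $F_\pm\in\overline U$ with ${\rm rank}(F_+-F_-)=1$, and let $G$ lie strictly between them. For $\eta$ small and $0<\delta\le\eta^2$, there is a pattern for $G$ with two kinds of cells:

(i) main cells, with gradient $F_+$ or $F_-$, of weight at most $C\delta^{-1}$;

(ii) layer cells, of weight at most $C\eta^{-4}\delta^\alpha$, whose gradients have determinant 1 and lie within distance $C\eta$ of the segment $[G,F_-]$.

The constants do not depend on $G$ and $F_\pm$.
\end{lemma}

Proof: The determinant is 1 along the segment. Hence, in a suitable direct orthonormal basis,
\[
G^{-1}F_\pm=I-r_\pm e_1\otimes e_2=\G(r_\pm e_2\otimes e_2),\qquad r_+r_-<0,\qquad |r_\pm|\le C.
\]
We assume $r_+>0$; the other case is obtained by changing the sign of the stream function. Let $\lambda=|r_-|/(r_++|r_-|)$ and $h=r_+\lambda/2$. For $z\in[0,1]$, let $V(\cdot,z)$ be the even, 1-periodic function with
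\[
V(0,z)=0,\qquad\partial_tV(t,z)=\min\{r_+t,\ zh,\ |r_-|(\tfrac12-t)\}\quad\mbox{for }0\le t\le\tfrac12 .
\]
For these $t$, $\partial_zV$ is $h$ times the length of $[0,t]\cap(z\lambda/2,\ \frac12-z(1-\lambda)/2)$. So $\nabla V$ is bounded and Lipschitz, uniformly in $r_\pm$. Note that $V(t,0)=0$, and that $V(t,z)=r_+t^2/2$ for $|t|<z\lambda/2$.

Let $P$ be an open unit square, and $P'$ the concentric open square at distance $\delta/\eta$ from $\partial P$. Choose a smooth $z:\R^2\to[0,1]$, positive exactly on $P$, equal to 1 on $P'$, with $|\nabla^iz|\le C(\eta/\delta)^i$ for $i=1,2$. Set
\[
\psi(x)=\delta^2V(x_2/\delta,z(x)),\qquad b(x)=\dist(x_2,\delta{\bf Z})-\tfrac12\delta\lambda z(x).
\]
Then $\psi=0$ outside $P$. On $E_+=\{b<0\}$ and on $E_-=P'\cap\{b>0\}$ we have $\nabla^2\psi=r_\pm e_2\otimes e_2$ exactly. On $O=(P\setminus\overline{P'})\cap\{b>0\}$, the Hessian lies within $C\eta$ of the segment $[0,r_-e_2\otimes e_2]$.

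The function $b$ is 2-Lipschitz. So, in each of these three sets, the distance to the boundary is at least $\min\{|b|/2,\dist(\cdot,\partial P\cup\partial P')\}$. On each half period, $b$ is monotone in $x_2$ with $|\partial_2b|\ge1/2$. Hence the integral of $|b|^{-s}$ over a square of side $\delta$ is at most $C\delta^{1+\alpha}$. We can cover $P$ by $C\delta^{-2}$ such squares, and $P\setminus P'$ by $C(\eta\delta)^{-1}$. This gives
\[
\omega(E_\pm)\le C\delta^{-1},\qquad\omega(O)\le C\eta^{-1}\delta^\alpha .
\]
Apply Lemma \ref{ps} in $O$. The map $G\,\Phi_{\tilde\psi}$ on $P$ is the required pattern.

\section{The junction of the lamellae with a wall}

Lemma \ref{lam} cannot be used with both $F_+$ and $F_-$ in $K$. The segment would then lie on the relative boundary of $U$, and the layer cells would leave $\overline U$. The following lemma, which is the core of the paper, overcomes this for one particular matrix.

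\begin{lemma}\label{jun}
There are a matrix $G_*\in U$, a compact set ${\cal K}\subset U$ and $d_0>0$, depending only on the wells, with the following property. For every integer $L\ge1$ and every $d\in(0,d_0)$, there is a pattern for $G_*$ with gradients in $K\cup{\cal K}$, total weight at most $CL/d$, and residual weight at most $C(L^{-\alpha}+Ld^{\alpha/2})$.
\end{lemma}

We fill a strip of length about $2L$ with lamellae of spacing $d$, join them to the two walls of the strip, and reflect. Four parameters are fixed on the way, in this order: $R\ge1$ large, $\Lambda\ge1$ large, $\theta$ small, $\beta$ small. Then $d_0$ is chosen small. {\bf In Sections 5.1 to 5.4 the constants depend only on the number $\gamma$ below}, provided that $\theta$, $\Lambda\theta$, $\Lambda\beta$ and $R\sqrt d$ are small.

\subsection{The choice of coordinates}

Changing the sign of $f$ and exchanging $e$ and $f$ if necessary, we may assume that $Ae\cdot Af>0$ and $\det(e,f)>0$. After a rotation, $Ae=(1,0)$ and $Af=(\gamma,1)/\sqrt{1+\gamma^2}$ with $\gamma>0$. Let $0<\theta\le\gamma/4$ and
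\[
g=\gamma-\theta,\qquad\tau=(g,1),\qquad n=(1,-g)=-J\tau .
\]
A linear change of the reference variable with determinant 1 brings us to $e=(1,0)$ and $f=\tau/\sqrt{1+\gamma^2}$. Since $\theta$ will depend only on $\gamma$, this affects only the constants in Lemma \ref{jun}. We write $y=x_2$ and $\xi=n\cdot x$.

By (\ref{cay}), $\G(re_2\otimes e_2)$ fixes $e$ and maps $\tau$ to $(g-r,1)$. Therefore
\begin{equation}\label{wells}
\G(re_2\otimes e_2)\in K\quad\mbox{for }r=-\theta\mbox{ and }r=2\gamma-\theta .
\end{equation}
For symmetric $Z$, define the two affine functions
\[
\ell_1(Z)=Z_{12},\qquad\ell_2(Z)=g-n\cdot Z\tau .
\]
Again by (\ref{cay}),
\[
|\G(\theta Z)e|^2=1-2\theta\ell_1(Z)+O(\theta^2),\qquad|\G(\theta Z)\tau|^2=1+\gamma^2-2\theta\ell_2(Z)+O(\theta^2),
\]
uniformly for bounded $Z$. Thus, given $c_1,C_1>0$ and for $\theta$ small enough,
\begin{equation}\label{crit}
|Z|\le C_1,\quad\ell_1(Z)\ge c_1,\quad\ell_2(Z)\ge c_1\quad\Longrightarrow\quad\G(\theta Z)\in U .
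\end{equation}
The conditions on the left define a compact convex set.

Finally, $\G(-\mu\,n\otimes n)=I-\mu\,\tau\otimes n$ fixes $\tau$ and maps $e$ to $e-\mu\tau$. It belongs to $U$ for $0<\mu\le\mu_*:=g/|\tau|^2$. We set
\[
G_*=I-\mu_*\,\tau\otimes n,\qquad\mbox{so that }G_*\tau=\tau\mbox{ and }G_*e\cdot\tau=0 .
\]

\subsection{The strip without lamellae}

Fix three smooth functions: $\rho_0:\R\to[0,1]$, equal to 1 on $(-\infty,0]$ and positive exactly on $(-\infty,1)$; $\mu_0:\R\to[0,1]$, equal to 0 on $(-\infty,1]$ and to 1 on $[2,\infty)$; and $\zeta_0$, vanishing on $[1,\infty)$, with $\zeta_0(0)=0$ and $\zeta_0'(0)=1$. Put
\[
\rho(y)=(1-\sqrt d)\,\rho_0(\beta(|y|-L)),\qquad\mu(y)=\Lambda\theta+(\mu_*-\Lambda\theta)\,\mu_0(\beta(|y|-L)),
\]
\[
\psi_0=\left\{\begin{array}{ll}
\frac12\mu\left[(1-\rho)^2-(|\xi|-\rho)_+^2\right]&\mbox{if }|\xi|\le1,\\[2mm]
\frac12\mu_*(1-\xi^2)+\big(\mu_*-\mu(1-\rho)\big)\,\beta^{-1}\zeta_0(\beta(|\xi|-1))&\mbox{if }|\xi|\ge1 .
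\end{array}\right.
\]
The function $\psi_0$ is even, belongs to $C^{1,1}$, and vanishes on the {\em walls} $\xi=\pm1$. Let $Y=\{\rho>0\}=\{|y|<L+1/\beta\}$; there $\mu=\Lambda\theta$. We distinguish four regions.

$\bullet$ In $\Pi=\{|\xi|<\rho(y)\}$, we have $\psi_0=p(y):=\frac12\Lambda\theta(1-\rho)^2$, and $|p''|\le C\Lambda\theta\beta^2$.

$\bullet$ In $O_1=\{\rho(y)<|\xi|<1,\ y\in Y\}$,
\begin{equation}\label{O1}
\nabla^2\psi_0=\theta\big(-\Lambda\,n\otimes n+O(\Lambda\beta)\big).
\end{equation}

$\bullet$ Let $P_0=\{|\xi|<1+1/\beta,\ |y|<L+2/\beta\}$, and let $O_2$ be $P_0$ minus the walls and minus $\overline{\Pi\cup O_1}$. In $O_2$,
\begin{equation}\label{O2}
\dist\big(\nabla^2\psi_0,\ \{-t\,n\otimes n:\ \Lambda\theta\le t\le\mu_*\}\big)\le C\beta .
\end{equation}

$\bullet$ Outside $P_0$, $\psi_0=\frac12\mu_*(1-\xi^2)$, which is a stream function of $G_*x$.

\subsection{The lamellae and their tips}

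{\bf The lamellae.} Define $y_j\in Y$, $j\in{\bf Z}$, by $\int_0^{y_j}dy/\rho=jd$. Since $\rho$ is Lipschitz, these points exist and accumulate only at the two ends of $Y$. Let $d_j=d\rho(y_j)$. Then $y_{j+1}-y_j\simeq y_j-y_{j-1}\simeq d_j$.

The function $q(y)=p(y)+\theta y^2/2$ satisfies $\theta/2\le q''\le2\theta$. So the slope of its piecewise affine interpolant at the points $y_j$ jumps at $y_j$ by an amount $2\gamma h_j$, with $h_j\simeq\theta d_j$. Let $y_j^\pm=y_j\pm h_j/2$. On each interval $[y_j^-,y_j^+]$, replace the interpolant by the parabola with second derivative $2\gamma$ which is tangent to it at both ends. Call the result $\tilde q$, and set $\psi_1=\tilde q(y)-\theta y^2/2$ in $\Pi$.This function is even and $C^1$. Its second derivative in $y$ is $2\gamma-\theta$ on $(y_j^-,y_j^+)$ and $-\theta$ on $(y_{j-1}^+,y_j^-)$. These are the two values in (\ref{wells}).

\medskip
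{\bf The tips.} We now modify $\psi_1$ near the curve $\Gamma=\{\xi=\rho(y),\ y\in Y\}$. Let
\[
m=\gamma/2,\qquad k=2/\gamma,\qquad n_1=(1,-m),\qquad n_2=(1,k).
\]
Let $X_j$ be the point of $\Gamma$ at height $y_j^+$. Let $X_j'$ be the point at height $y_j^-$ on the line through $X_{j-1}$ with direction $(m,1)$. The tangent to $\Gamma$ is $(g+O(\beta),1)$, and $g-m\ge\gamma/4$. Hence the first component of $X_j-X_j'$ is positive and $\simeq d_j$, and this vector has direction $(1,\kappa_j)$ with $\kappa_j\simeq\theta$.

Let $T_j\subset\Pi$ be the curvilinear triangle bounded by $[X_j',X_{j-1}]$, $[X_j',X_j]$ and $\Gamma$. It has diameter $\simeq d_j$ and lies between the heights $y_{j-1}^+$ and $y_j^+$. So the $T_j$ are disjoint, and their curved sides cover $\Gamma$.

Write $z=x-X_j'$, and let $\pi_j$ be the polynomial which equals $\psi_1$ for $y_{j-1}^+<y<y_j^-$. For $y_j^-<y<y_j^+$ we have $\psi_1=\pi_j+\gamma z_2^2$. The squares of three pairwise independent linear forms are a basis of the quadratic forms. So there are unique $a_j,b_j,c_j$ with
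\begin{equation}\label{jc}
\gamma z_2^2=-a_j(n_1\cdot z)^2+b_j(n_2\cdot z)^2+c_j(z_2-\kappa_jz_1)^2 .
\end{equation}
These are the junction conditions. Evaluating the associated bilinear forms on the pairs $((k,-1),(1,\kappa_j))$ and $((m,1),(1,\kappa_j))$, we get
\[
a_j=\frac{\gamma\kappa_j}{(k+m)(1-m\kappa_j)}\simeq\theta,\qquad b_j=\frac{\gamma\kappa_j}{(k+m)(1+k\kappa_j)}\simeq\theta .
\]
We redefine
\[
\psi_1=\pi_j-a_j(n_1\cdot z)^2+b_j(n_2\cdot z)_+^2\quad\mbox{in }T_j .
\]
On $[X_j',X_{j-1}]$ we have $n_1\cdot z=0$ and $n_2\cdot z\le0$. On $[X_j',X_j]$ we have $n_2\cdot z\ge0$ and $z_2=\kappa_jz_1$, and (\ref{jc}) applies. So on both segments the new function and the old one agree to first order. We define $\psi_1$ in the triangles $-T_j$ by evenness. For small $d$ they do not meet the $T_j$.

\medskip
{\bf The gradient at the tips.} In $T_j$ we have $\nabla^2\psi_1=\theta Z$, with
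\[
Z=-e_2\otimes e_2-\frac{2a_j}\theta\,n_1\otimes n_1+\frac{2b}\theta\,n_2\otimes n_2,\qquad b\in\{0,b_j\}.
\]
A direct computation gives
\[
\ell_1(Z)=\frac{2a_j}\theta\,m+\frac{2b}\theta\,k,\qquad
\ell_2(Z)=\frac{2a_j}\theta(1+mg)(g-m)+\frac{2b}\theta(kg-1)(g+k).
\]
Since $g-m\ge\gamma/4$ and $kg\ge3/2$, we conclude that
\begin{equation}\label{tips}
|Z|\le C,\qquad\ell_1(Z)\ge c,\qquad\ell_2(Z)\ge c\qquad\mbox{in }\pm T_j .
\end{equation}
Let $\varphi=(\psi_1-p)/\theta$ in $\Pi$. By the interpolation estimate for $\tilde q-q$ and by (\ref{tips}),
\begin{equation}\label{phi}
|\varphi|\le C(d\rho)^2\mbox{ and }|\nabla\varphi|\le Cd\rho\mbox{ in }\Pi,\qquad\nabla^2\varphi=Z+O(\Lambda\beta^2)\mbox{ in }\pm T_j .
\end{equation}

\subsection{The transition layer}

We extend $\varphi$ across $\Gamma$ and cut it off before the wall, keeping $\ell_2$ positive. The positivity of $\ell_1$ will come from (\ref{O1}).

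Straighten $\Gamma$ by setting $\hat\varphi(x_1,y)=\varphi(x_1+\rho(y),y)$. Where the gradient and the Hessian are bounded, this change of variables and its inverse alter the Hessian by $O(\beta)$. Write the new variable as $a\tau+bn$. Then $\Gamma$ becomes $\{b=0,\ a\in Y\}$, and
\[
\ell_2(\nabla^2\hat\varphi)=g-\partial_a\partial_b\hat\varphi .
\]
Let $v_0(a)$ and $v_1(a)$ be the traces of $\hat\varphi$ and $\partial_b\hat\varphi$ on $b=0$. The functions $v_0'$ and $v_1$ are continuous and piecewise smooth on $Y$. Since the sides of the $T_j$ cover $\Gamma$, (\ref{tips}) and (\ref{phi}) give
\[
|v_0|\le C(d\rho)^2,\qquad|v_0'|+|v_1|\le Cd\rho,\qquad|v_0''|+|v_1'|\le C,\qquad g-v_1'\ge c .
\]
For $a\in Y$ and $0<b<Rd\rho(a)$, put
\[
\phi(a,b)=v_0(a)+\int_a^{a+b}v_1(t)\,dt,\qquad\chi(a,b)=\chi_0\Big(\frac b{Rd\rho(a)}\Big),\qquad\hat\varphi=\chi\phi .
\]
Here $\chi_0:\R\to[0,1]$ is smooth, equal to 1 on $(-\infty,1/2]$ and to 0 on $[1,\infty)$. Put $\hat\varphi=0$ in the rest of $\{b>0\}$.

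Since $Rd$ is small, $\rho\simeq\rho(a)$ on $[a,a+b]$, and also at the height $a-gb$ of the point considered. The function $\phi$ has the traces $v_0$ and $v_1$, and
\[
|\phi|\le CR(d\rho)^2,\qquad|\nabla\phi|\le Cd\rho,\qquad|\nabla^2\phi|\le C,\qquad\partial_a\partial_b\phi=v_1'(a+b).
\]
Also $|\nabla^i\chi|\le C(Rd\rho)^{-i}$ for $i=1,2$. Hence $\nabla^2\hat\varphi=\chi\nabla^2\phi+O(1/R)$, and
\[
\ell_2(\nabla^2\hat\varphi)\ge\chi c+(1-\chi)g-C/R .
\]
We fix $R$ large, return to the original variables, and extend $\varphi$ to $\{\xi<-\rho\}$ by evenness. With a smaller $c$, we get
\begin{equation}\label{layer}
|\nabla^2\varphi|\le C,\qquad\ell_2(\nabla^2\varphi)\ge c\qquad\mbox{a.e. in }O_1 .
\end{equation}
Since $|n|^2Rd<\sqrt d$, the function $\varphi$ vanishes near the walls and outside $\overline{\Pi\cup O_1}$. It is $C^1$, including at the two ends of $\Pi$, where $\rho\to0$. Its gradient is locally Lipschitz away from these two points, with bounded derivative. Thus
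\[
\psi=\psi_0+\theta\varphi\in C^{1,1},\qquad\psi=\psi_1\mbox{ in }\Pi .
\]

Adding $-\Lambda\,n\otimes n$ to a matrix increases $\ell_1$ by $\Lambda g$ and leaves $\ell_2$ unchanged. By (\ref{O1}) and (\ref{layer}), we can therefore fix $\Lambda$ so that $Z=\nabla^2\psi/\theta$ satisfies
\begin{equation}\label{O1bis}
|Z|\le C\Lambda,\qquad\ell_1(Z)\ge1,\qquad\ell_2(Z)\ge c/2\qquad\mbox{a.e. in }O_1 .
\end{equation}
Next we fix $\theta$ so that (\ref{crit}) applies to (\ref{tips}) and to (\ref{O1bis}). Then we fix $\beta$ so small that, in addition, $\G$ maps into $U$ the closed $C\beta$-neighbourhood of the segment in (\ref{O2}).

In each of $O_1$ and $O_2$, the Hessian of $\psi$ now lies in a compact convex set which is independent of $L$ and $d$ and which $\G$ maps into $U$. We apply Lemma \ref{ps} in $O_1$ and in $O_2$, with a small fixed $\eta$, and still call the result $\psi$. Everywhere, $\nabla^2\psi$ is bounded and close to a matrix of rank at most one, so Lemma \ref{gen} applies. The map $\Phi_\psi$ is piecewise affine. Its gradient lies in $K$ on the lamellae. Elsewhere it lies in a compact set ${\cal K}_0\subset U$ independent of $L$ and $d$.

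\subsection{The reflections and the count of the weights}

From now on the constants may depend on $R,\Lambda,\theta,\beta$ and $s$.

Since $\psi=0$ on the walls, $J\nabla\psi$ is parallel to $\tau$ there. So $Z_\pm$ preserve each wall and the strip $\Sigma=\{|\xi|<1\}$. The displacement $w(x)=\Phi_\psi(x)-G_*x$ is parallel to $\tau$ on the walls. It vanishes outside $\{|\xi|<1+1/\beta,\ |y|<L+C_0\}$, for some fixed $C_0$.

Let $S$ be the linear map with $S\tau=\tau$ and $Se=-e$. Let $S'$ be the orthogonal reflection fixing $\tau$. The map
\begin{equation}\label{mirror}
G\mapsto S'GS
\end{equation}
preserves $\det G$, $|Ge|$ and $|Gf|$, and changes the sign of $Ge\cdot Gf$. It fixes $G_*$, because $G_*e\cdot\tau=0$.

Define $\tilde w=w$ on $\Sigma$, and $\tilde w(x)=S'w(Sx+2e)$ for $1\le\xi\le3$. Since $S'w=w$ on the walls, $\tilde w$ is continuous across $\xi=1$, and $\tilde w(x)=w(x-4e)$ on $\xi=3$. Continue $\tilde w$ with period $4e$ up to $\xi=4L+1$. Put $\tilde w(x)=w(x-4Le)$ for $\xi\ge4L+1$, and $\tilde w=w$ for $\xi\le-1$. Then $G_*x+\tilde w$ is piecewise affine on the parallelogram
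\[
P=\{-1-1/\beta<\xi<4L+1+1/\beta,\ |y|<L+C_0\}
\]
and equals $G_*x$ on $\partial P$. Its gradients lie in $K\cup{\cal K}$, where ${\cal K}={\cal K}_0\cup S'{\cal K}_0S$.

We count the weights in one of the $2L+1$ strips, using $\sum_jd_j\le CL$.

$\bullet$ The lamellae are trapezoids of length at most $C\rho(y_j)$ and height at most $Cd_j$. Their weight is at most $C\sum_j\rho(y_j)\le CL/d$.

$\bullet$ Each $\pm T_j$ consists of two cells. Together these weigh at most $C\sum_jd_j^{1+\alpha}\le CLd^\alpha$.

$\bullet$ For $|y|<L$, the set $O_1$ consists of two bands of width $\simeq\sqrt d$. By Lemma \ref{ps}, its cells weigh at most $C\omega(O_1)\le C(Ld^{\alpha/2}+1)$.

$\bullet$ The rest of the strip has bounded size, and its cells weigh at most $C$.

The two parts of $P$ outside the strips contribute at most $CL$. So the residual weight is at most $C(L^2d^{\alpha/2}+L)$, and the total weight is at most $CL^2/d$.

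The diameter and the inradius of $P$ are both $\simeq L$. We rescale $P$ to diameter 1, which fixes $r_0$ and multiplies the weights by at most $CL^{-1-\alpha}$. This proves Lemma \ref{jun}.

\section{Proof of Theorem 1 and proof of Corollary 1}

\subsection{The reduction to the matrix $G_*$}

Since $\det A=\det G_*$, there is a nonzero vector whose images under $A$ and $G_*$ have the same length. So there is $G_1\in SO(2)G_*$ with ${\rm rank}(G_1-A)=1$. For $0\le t\le1$, let
\[
A_t=A+t(G_1-A),\qquad U_t=\{G:\ \det G=1,\ |Ge|\le|A_te|,\ |Gf|\le|A_tf|\}.
\]
The functions $t\mapsto|A_te|$ and $t\mapsto|A_tf|$ are smooth and convex, and they are smaller at 1 than at 0. So their derivatives at 0 are negative. We fix $t_0>0$ so small that both derivatives are at most $-c$ on $[0,2t_0]$, and
\[
{\cal K}\cup\{G_*,F\}\subset U_{2t_0}.
\]
For $0<t\le2t_0$, the set $U_t$ is a compact subset of $U$. It decreases with $t$, and it contains the segment between any two of its rank-one connected points. Moreover, for $0<\eta<t$,
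\begin{equation}\label{drift}
\det G=1\mbox{ and }\dist(G,U_t)\le c\eta\quad\Longrightarrow\quad G\in U_{t-\eta}.
\end{equation}

\begin{lemma}\label{step}
There is $\eta_0\in(0,t_0)$ with the following property. Let $t\in[t_0,2t_0]$, $G\in U_t$, $0<\eta\le\eta_0$, and let $N\ge20$ be an integer. Then there is a pattern for $G$, with gradients in $K\cup U_{t-\eta}$, such that for every $s\in(0,1)$:

(i) its total weight is at most $C\eta^{-2N^5}$;

(ii) if $N\alpha\ge20$, its residual weight is at most $C\eta$.
\end{lemma}

Proof: We laminate three times by Lemma \ref{lam}, with periods $\delta_i=\eta^{N^i}$, $i=1,2,3$. As tolerance we take a small fixed multiple of $\eta$. The second and third laminations are inserted by Lemma \ref{sub} into the main cells of the previous one. A lamination is skipped on cells where its goal is already met.

$\bullet$ Along the rank-one line $G(I+\lambda\,e\otimes Je)$, $\lambda\in\R$, the determinant and the image of $e$ are constant, while the image of $f$ tends to infinity. So $G$ lies on a rank-one segment of $U_t$ whose endpoints satisfy $|F_\pm f|=|A_tf|$.

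$\bullet$ Exchanging the roles of $e$ and $f$, each of these endpoints lies on a rank-one segment of $U_t$ whose endpoints satisfy both $|F_\pm e|=|A_te|$ and $|F_\pm f|=|A_tf|$. By (\ref{gram}), these are rotations of $A_t$ or of its image under (\ref{mirror}).

$\bullet$ We split $A_t$ with $F_+=A$ and $F_-=G_1$, noting that $[A_t,G_1]\subset U_t$. Its rotations and mirror images are split in the corresponding way. The main cells now have gradients in $K\cup SO(2)G_*$.

By (\ref{drift}), all the layer cells have gradients in $U_{t-\eta}$. In the main cells with gradient in $SO(2)G_*$, we insert the suitably rotated pattern of Lemma \ref{jun}, with $L=\lceil\eta^{-N^4}\rceil$ and $d=\eta^{N^5}$.

By Lemma \ref{sub}, the total weight is at most $C\eta^{-4}(\delta_1\delta_2\delta_3)^{-1}L/d$, which gives (i). The residual weight is at most
\[
C\eta^{-4}\Big(\delta_1^\alpha+\frac{\delta_2^\alpha}{\delta_1}+\frac{\delta_3^\alpha}{\delta_1\delta_2}\Big)+C\,\frac{L^{-\alpha}+Ld^{\alpha/2}}{\delta_1\delta_2\delta_3}.
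\]
If $N\alpha\ge20$, the exponents of $\eta$ in these five terms are at least $16$, $19N-4$, $18N^2-4$, $17N^3$ and $9N^4-3N^3$. This gives (ii).

\subsection{Proof of Theorem 1}

{\bf Part 1.} Let $\eta_k=2^{-k}\eta_0$ and $N_k=20+\lfloor k^{1/10}\rfloor$. Start from $u_0=Fx$, with the single cell $\Omega$. For $k\ge1$, define $u_k$ by inserting into every residual cell of $u_{k-1}$ the pattern of Lemma \ref{step}, with
\[
t=2t_0-\sum_{1\le i<k}\eta_i\ge t_0,\qquad\eta=\eta_k,\qquad N=N_k .
\]
By induction, the residual gradients of $u_{k-1}$ lie in this $U_t$, so the definition makes sense. The sequence does not depend on $s$. We extend each $u_k$ by $Fx$ outside $\Omega$.

Fix $s$, and let ${\cal R}_k$ be the residual weight of $u_k$. We have ${\cal R}_0=\omega(\Omega)<\infty$, so every ${\cal R}_k$ is finite by Lemma \ref{step}(i). As soon as $N_k\alpha\ge20$, Lemma \ref{step}(ii) gives ${\cal R}_k\le C2^{-k}{\cal R}_{k-1}$. Hence
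\[
{\cal R}_k\le C^{k+1}2^{-k^2/2}.
\]
By Lemma \ref{sub}(ii) and Lemma \ref{step}(i),
\[
\sum_{k\ge1}[\nabla u_k-\nabla u_{k-1}]_s\le C\sum_{k\ge1}{\cal R}_{k-1}\,2^{Ck^{3/2}}<\infty .
\]

The maps $u_k$ are uniformly Lipschitz. The residual cells of $u_k$ have total area at most $C{\cal R}_k$, and its other cells are never modified again. Therefore $\nabla u_k$ converges in $L^1(\Omega)$, and $u_k$ converges uniformly to a solution $u$ of (\ref{pb}). By Fatou's lemma,
\begin{equation}\label{reg}
[\nabla u-F]_s<\infty\qquad\mbox{for every }s\in(0,1).
\end{equation}
Since $\nabla u$ is bounded, $|\nabla u(x)-\nabla u(x')|^p\le C_p|\nabla u(x)-\nabla u(x')|$. So (\ref{reg}) with $s=\sigma p$ gives $\nabla u\in W^{\sigma,p}(\Omega)$.

\medskip
{\bf Part 2.} Let $u$ solve (\ref{pb}), and let $E=\{\nabla u\in SO(2)A\}$. Then $1_E$ is a Lipschitz function of $\nabla u$. It is not constant: otherwise $u$ would be affine with gradient in $K$, by the Liouville--Reshetnyak theorem, whereas $F\notin K$. For $\sigma p\ge1$, a characteristic function in $W^{\sigma,p}$ of a connected open set is constant \cite{Br}. This excludes these spaces.

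If $\nabla u\in BV(\Omega)$, then $E$ has finite perimeter in $\Omega$. By \cite{DM}, $u$ is then locally a simple laminate, and its interfaces are segments with both endpoints on $\partial\Omega$. Such a segment $[x,x']$ is parallel to $e$ or to $f$, and $u$ is affine along it. Hence $|u(x)-u(x')|=|A(x-x')|>|F(x-x')|$, which contradicts the boundary condition.

\subsection{Proof of Corollary 1}

The passage from regularity to energy by mollification follows \cite{RTZ}. Let $w=u-Fx$, extended by zero, and let $w_\ep$ be its mollification at scale $\ep$. By (\ref{reg}),
\[
\int_{\R^2}\big(|\nabla w_\ep-\nabla w|+\ep|\nabla^2w_\ep|\big)\,dx\le\frac C{\ep^2}\int_{\R^2}\int_{|z|<\ep}|\nabla w(x+z)-\nabla w(x)|\,dz\,dx\le C\ep^s .
\]
Choose $\chi_\ep\in C_c^\infty(\Omega)$, equal to 1 where $\dist(\cdot,\partial\Omega)\ge\ep$, with $|\nabla^i\chi_\ep|\le C\ep^{-i}$ for $i=0,1,2$. Let $v=Fx+\chi_\ep w_\ep$.

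The subset of $\Omega$ where $\chi_\ep\ne1$ has area at most $C\ep$, and $|w_\ep|\le C\ep$ on it. So $|\nabla v|+\ep|\nabla^2v|\le C$ there, and this set contributes at most $C\ep$ to the energy. Elsewhere, $\dist^2(\nabla v,K)\le C|\nabla w_\ep-\nabla w|$. Thus ${\cal E}^\ep\le C\ep^s$.

Suppose that ${\cal E}^\ep\le C\ep$ along a sequence $\ep\to0$. The gradients of almost minimizers are then bounded in $BV(\Omega)$, and their distance to $K$ tends to zero in $L^2$. A subsequence converges in $W^{1,1}$ to a solution of (\ref{pb}) with gradient in $BV$. This contradicts part 2 of Theorem 1.

\section{Appendix: proof of Lemma \ref{ps}}

Let $D(x)=\dist(x,\partial O)$. Decompose $O$ into dyadic squares of side $\simeq\eta^3D$, in such a way that adjacent squares have sides in ratio at most 4. Join the centre of each square to all the vertices of squares lying on its boundary. This gives a conforming, locally finite triangulation. Up to similarity, only finitely many configurations of a triangle and its neighbours occur, and they do not depend on $O$ or $\eta$.

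We use the element of Powell and Sabin \cite{PS}. Each triangle is split into six by joining its incentre to its vertices and to the incentres of its neighbours. For arbitrary values and gradients prescribed at the original vertices, there is a unique $C^1$ function which takes them and is quadratic on each small triangle. Its restriction to an original triangle $T$ depends linearly on the data at the three vertices of $T$ alone, and quadratic polynomials are reproduced. Let $h$ be the diameter of $T$. By the finiteness of the configurations, values of size $ah^2$ and gradients of size $ah$ produce derivatives of order $i\le2$ bounded on $T$ by $Cah^{2-i}$.

Let $\psi_r$ be the mollification of $\psi$ with a nonnegative radial kernel supported in the disc of radius $r$. For $r<D(x)$, convexity gives $\nabla^2\psi_r(x)\in{\cal C}$. Moreover, at such a point $x$,
\[
|\nabla^3\psi_r|\le CM/r,\qquad|\partial_r\psi_r|\le CMr,\qquad|\partial_r\nabla\psi_r|\le CM .
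\]
At each original vertex $x$, prescribe the value and the gradient of $\psi_r$ with $r=r(x):=\eta^2D(x)$. Let $\tilde\psi$ be the resulting function in $O$, and put $\tilde\psi=\psi$ outside $O$.

Fix an original triangle $T$ with a vertex $x_0$, and let $r=r(x_0)$, so that $h\simeq\eta r$. At the other vertices, $|r(x)-r|\le\eta^2h$. Compare the prescribed data with the second order Taylor polynomial of $\psi_r$ at $x_0$. The values differ by at most
\[
CM(h^3/r+\eta^2hr)\le CM\eta h^2,
\]
and the gradients by at most $CM(h^2/r+\eta^2h)\le CM\eta h$. Hence $|\nabla^2\tilde\psi-\nabla^2\psi_r(x_0)|\le CM\eta$ on $T$.

The same comparison gives $|\tilde\psi-\psi|\le CMD^2$ and $|\nabla\tilde\psi-\nabla\psi|\le CMD$ in $O$. Together with the bound on the Hessian, this shows that $\tilde\psi\in C^{1,1}$, with $\nabla\tilde\psi=\nabla\psi$ outside $O$. Finally, each small triangle in $T$ has weight at most $Ch^{2-s}$. The sum of the weights is therefore at most $C\int_O(\eta^3D)^{-s}\,dx\le C\eta^{-3}\omega(O)$.

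\end{document}
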